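\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand\F{\mathbb{F}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\cC{\mathcal{C}}
\newcommand\cA{\mathcal{A}}
\newcommand\e{\varepsilon}
\def\gend#1{\langle#1\rangle}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\supp}{supp}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Near-fields of finite exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every positive characteristic we construct an infinite near-field
whose multiplicative group has two generators and finite exponent.
Its affine group is an infinite sharply $2$-transitive group, also
with two generators and finite exponent. This answers a question of
Hull and Osin, and the split case of a question of Mayr.
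\end{abstract}

\maketitle

\noindent
In \cite{Zassenhaus}, Zassenhaus classified the finite near-fields.
A near-field satisfies the axioms for a division ring, except that
only one distributive law is required. To give one is the same as to
give a group of automorphisms of an abelian group that permutes the
nonzero elements simply transitively. By passing to the affine group,
it is also the same as to give a split sharply $2$-transitive group.
In particular the multiplicative group acts ``freely'': no element
except~$1$ fixes any vector except~$0$. In the finite case it is
therefore the fundamental group of a spherical space form.

Our first aim is to settle the Burnside problem for near-fields.
Jacobson \cite{Jacobson} proved that a division ring with periodic
multiplicative group is commutative, hence finite if that group has
finite exponent. A near-field is known to be finite if its
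multiplicative group is a $2$-group (Suchkov \cite{Suchkov}) or has
exponent dividing $2^j\cdot9$ (Jabara and Mayr \cite{JM}). Mayr
\cite{Mayr} asked whether every sharply $2$-transitive group with
point stabilizers of finite exponent is finite. Amelio \cite{Amelio}
recently found counterexamples in every large characteristic congruent
to $3$ modulo~$4$. His groups do not split, so they do not come from
near-fields, and to our knowledge the split case has remained open.
We show that infinite near-fields of finite exponent exist in every
positive characteristic.

Our second aim is finite generation. Andr\'e and Guirardel \cite{AG}
constructed infinite finitely generated sharply $2$-transitive groups,
but theirs have elements of infinite order. Amelio's groups are not
finitely generated, and he records as open the question, raised by
Hull and Osin \cite[\S6]{HO}, whether an infinite finitely generated
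group of finite exponent can have a faithful $2$-transitive action.
The affine groups of our near-fields do. (We make no such claim for
the free Burnside groups.)

As in Allcock's treatment of free actions in
\cite{Allcock}, we decide freeness on the subgroup generated by the
elements of prime order. We build a group $G$ whose
prime-order elements are all central, and form the algebra $\Lambda$
spanned by $G$ in which they become scalars. Then $G$ acts freely on
\emph{every} nonzero $\Lambda$-module. So we may impose linear
relations one at a time until the action becomes transitive, provided
only that the module never collapses to~$0$. That periodic groups with
central prime-order elements have free actions is known
(see \cite{ZLMS}); the work here lies in obtaining transitivity.
Collapse is prevented by a count, which is the inequality
\eqref{eq-count} in the proof of lemma~\ref{lem-step}. The count rests
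on theorem~\ref{thm-generic}, which supplies elements that behave like
new free generators although the group is already generated.

No small cancellation theory is needed to read the paper. We quote
three results on free Burnside groups, stated as theorems
\ref{thm-Ol}--\ref{thm-Coulon}. Beyond these we use only standard
facts, such as the cube-freeness of the Thue--Morse sequence.

\medskip
For any group $\Phi$ we write $\Phi^n$ for the subgroup generated by
all $n$th powers. When $\Phi$ is free on a set $Y$ we write $B(Y)$ for
the free Burnside group $\Phi/\Phi^n$; the exponent $n$ will be fixed.
A sequence or word contains a $k$th power if it contains $k$
consecutive copies of some nonempty block. Graphs may have loops and
multiple edges, and a path is reduced if it never follows an edge by
its reverse. Ideals and modules are left ideals and left modules.

\section{The near-fields}
\label{sec-statements}

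\noindent
Suppose a group $G$ acts by automorphisms on an abelian group $V$,
simply transitively on $V-\{0\}$. Fix $v\neq0$ and define
$(gv)\cdot w=gw$ and $0\cdot w=0$. This makes $V$ a near-field with
identity $v$ and multiplicative group $G$, and every near-field arises
in this way. Its characteristic is the additive order of~$v$. Its
affine group $V\rtimes G$ acts sharply $2$-transitively on~$V$.

\begin{theorem}[Near-fields of finite exponent]
\label{thm-near-field}
For every prime $\ell$ there is an infinite near-field of
characteristic $\ell$ whose multiplicative group is generated by two
elements and has finite exponent. For $\ell=2$ this group may be taken
to be a $3$-group.
\end{theorem}

\begin{theorem}[Sharply $2$-transitive groups]
\label{thm-s2t}
In every positive characteristic there is an infinite split sharply
$2$-transitive group that is generated by two elements and has finite
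exponent.
\end{theorem}

Both come from the following more precise statement.

\begin{theorem}[The construction]
\label{thm-main}
Suppose $K$ is a finite or countable field and $p$ is an odd prime,
and that the roots of unity of $p$-power order in $K$ form a finite
nontrivial group. Let $n$ be a sufficiently large power of $p$, let
$F$ be free of rank~$2$, and set
$$\Gamma=F/(F^n)^n.$$
Then there is a central extension $G$ of $\Gamma$ by $K^*$ with the
following properties.
\begin{enumerate}
\item\label{item-action}
$G$ acts on a $K$-vector space, with $K^*$ acting by scalars, simply
transitively on the nonzero vectors.
\item\label{item-finite}
If $K$ is finite then $G$ is generated by two elements, and is the
multiplicative group of $2^{\aleph_0}$ pairwise nonisomorphic
near-fields.
\end{enumerate}
\end{theorem}

The group $\Gamma$ has exponent dividing $n^2$. It is infinite because
it maps onto the free Burnside group $F/F^n$.

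\begin{remark}[Characteristic $0$]
Taking $K=\Q(\sqrt{-3})$ and $p=3$ gives a noncommutative near-field of
characteristic~$0$ in which every $n^2$th power is central. By a
theorem of Kaplansky this cannot happen in a division ring.
\end{remark}

\begin{remark}[Why scalars]
\label{rem-scalars}
In the finite groups of \cite{Allcock}, the prime-order elements may
generate a subgroup with a binary tetrahedral factor. A
look at spanned algebras shows why this is of no use here.
Suppose the multiplicative group of a near-field $V$ of characteristic
$\ell>0$ has a normal subgroup $Q_8$. This subgroup spans a copy of
$M_2(\F_\ell)$ in $\End V$, the analogue of the quaternions in
\cite[Lemma~3.10]{Allcock}. The vectors killed by some nonzero element
of this algebra form an invariant set containing a nonzero vector. By
transitivity this set is all of $V$, which forces $V\cong\F_\ell^2$.
\end{remark}

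We deduce the first two theorems now. The proof of
theorem~\ref{thm-main} occupies sections
\ref{sec-preparation}--\ref{sec-addition}.

\begin{proof}[Proof of theorem~\ref{thm-near-field}]
Take $K=\F_{\ell^3}$ and let $p$ be a prime factor of the odd number
$\ell^2+\ell+1$. Then $G$ has exponent dividing $(|K|-1)n^2$. For the
last claim take $K=\F_4$ and $p=3$ instead.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm-s2t}]
Take $V$ and $G$ from the previous proof, and let $e$ be the exponent
of $G$. If $g\neq1$ then $1+g+\dots+g^{e-1}$ vanishes on $V$, because
$g$ fixes its image. So every element of $V\rtimes G$ outside $V$ has
order dividing~$e$. The nontrivial translations have order~$\ell$.

Now let $g_1,g_2\neq1$ generate $G$ and let $t$ be a nontrivial
translation. The group $A=\gend{g_1,tg_2t^{-1}}$ maps onto $G$. If it
contains a nontrivial translation then it contains them all, so
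$A=V\rtimes G$. Otherwise $A\cong G$ has a central element whose
linear part is a scalar other than~$1$. This element has a unique
fixed point, which $A$ must fix. That is impossible, since $g_1$ fixes
only $0$ and $tg_2t^{-1}$ fixes only $t(0)$.
\end{proof}

\section{Preparation}
\label{sec-preparation}

\noindent
In this section we show that branching graphs contain long paths
without high powers, and that words without high powers are nontrivial
in Burnside groups. Both facts have many relatives. The first lemma is
of the kind proved by Pegden \cite{Pegden}, and our induction follows
Rosenfeld's method \cite{Rosenfeld}. Lemma~\ref{lem-marked} is close to
results from Adian's theory of periodic products \cite{AdianProducts}.

\begin{lemma}[Power-free paths]
\label{lem-paths}
For every integer $D\geq1$ there is $k>D$ with the following property.
Let $\Delta$ be a nonempty finite graph with all degrees at least~$2$,
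in which any $D$ consecutive vertices of a reduced path include one of
degree at least~$3$. Suppose each reduced path $ff'$ of length~$2$ has
a label, and that $f$ and the label determine $f'$. Then there are
arbitrarily long reduced paths whose sequences of labels contain no
$k$th power.
\end{lemma}

\begin{proof}
Set $\theta=2^{-1/(2D)}$ and choose $k>D$ with
$2\sum_{j\geq1}\theta^{(k-1)j}\leq1-\theta$. Start with any directed
edge and extend it to a random reduced path, choosing uniformly at
each step. Given the path so far, the probability that the next $s$
labels take prescribed values is at most
$2^{-\lfloor s/D\rfloor}\leq2\theta^{2s}$.

Let $P_t$ be the probability that the first $t$ labels contain no
$k$th power. We prove $P_{t+1}\geq\theta P_t$ by induction on $t$. If
a $k$th power first appears at step $t+1$, with a block of length $j$,
then the last $s=(k-1)j$ labels are prescribed by the earlier ones,
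and these contain no $k$th power. By induction
$P_{t+1-s}\leq\theta^{-s}P_t$. Summing over the possible $j$ gives
$$
P_t-P_{t+1}\leq\sum_{j\geq1}2\theta^{(k-1)j}P_t\leq(1-\theta)P_t.
$$
Since $P_0=1$, every $P_t$ is positive.
\end{proof}

From now on $k$ is the constant given by this lemma for $D=5000$. The
next three theorems hold for all sufficiently large odd~$n$.

\begin{theorem}[Ol'shanskii]
\label{thm-Ol}
Let $\Phi$ be free on a finite or countable set $Y$ with $|Y|\geq2$.
Then every finite subgroup of $B(Y)$ is cyclic. Furthermore, there is
a set $\cA\subseteq\Phi$ of ``periods'' such that
\begin{enumerate}
\item each period has order $n$ in $B(Y)$, and each element of $B(Y)$
is conjugate to a power of a period;
\item $\Phi^n/[\Phi^n,\Phi]$ is free abelian, with basis the images of
the elements $A^n$ for $A\in\cA$.
\end{enumerate}
\end{theorem}

\begin{proof}
See \cite{Ol}: section~19, especially Theorem~19.4, and Theorem~31.1
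together with Lemma~18.2.
\end{proof}

\begin{theorem}[\v Sirvanjan \cite{Sirvanjan}]
\label{thm-Sir}
If $Y$ is finite or countable then $B(Y)$ embeds in $B(a,b)$.\qed
\end{theorem}

We need Coulon's criterion only in rank~$3$. Given a number $\xi$, a
\emph{move} replaces a reduced word $w'u^iw''$, where $i>n/2-\xi$, by
the reduced form of $w'u^{i-n}w''$.

\begin{theorem}[Coulon \cite{Coulon}]
\label{thm-Coulon}
There is a number $\xi$, independent of $n$, such that a reduced word
in $a,b,z$ is trivial in $B(a,b,z)$ if and only if some finite sequence
of moves takes it to the empty word.\qed
\end{theorem}

We assume from now on that these three theorems hold for $n$, and that
$n/2-\xi\geq2k+2$. In particular,
\begin{equation}
\label{eq-tenth}
\parbox{0.8\textwidth}{a nonempty reduced word in $a,b$ that contains
no tenth power is nontrivial in $B(a,b)$,}
\end{equation}
because no move applies to it.

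\begin{lemma}[Marked words]
\label{lem-marked}
Let $E$ be a countable set of letters, some of which are marked. Let
$e_1,\dots,e_r$ be marked letters or their inverses, with $r\geq1$, and
let $c_0,\dots,c_r$ lie in the subgroup of $B(E)$ generated by the
unmarked letters. Suppose that
\begin{enumerate}
\item\label{item-reduced} $c_i\neq1$ whenever $e_{i+1}=e_i^{-1}$, and
\item\label{item-aperiodic} the sequence $(c_1,e_2),\dots,(c_{r-1},e_r)$
contains no $k$th power.
\end{enumerate}
Then $c_0e_1c_1\cdots e_rc_r\neq1$ in $B(E)$.
\end{lemma}

\begin{proof}
First suppose $E=\{a,b,z\}$ with only $z$ marked. We treat this case
under the weaker assumption that \eqref{item-aperiodic} holds with
$2k+1$ in place of $k$. Consider the words $w_0e_1w_1\cdots e_rw_r$ in
which each $w_i$ is a reduced word in $a,b$ representing $c_i$. They
are reduced by \eqref{item-reduced}, and they are nonempty. By
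theorem~\ref{thm-Coulon} it suffices to show that moves preserve this
set of words.

Suppose a move is applied to a subword $u^s$. If $z^{\pm1}$ occurs
$j\geq1$ times in $u$, then $sj-1$ consecutive pairs $(c_i,e_{i+1})$
have period~$j$. They contain an $(s-1)$st power, contrary to
$s-1\geq2k+1$. So $u^s$ lies within some $w_i$. The move replaces
$w_i$ by another word representing $c_i$, and \eqref{item-reduced}
shows that no letter $z^{\pm1}$ cancels. This finishes the special case.

In general, let $Y$ consist of the unmarked letters and a new letter
$y_e$ for each marked~$e$. Regard $B(Y)$ as a subgroup of $B(a,b)$ by
theorem~\ref{thm-Sir}. Define $B(E)\to B(a,b,z)$ by fixing the
unmarked letters and sending each marked $e$ to $y_ezy_ezy_e$. Write
$y_i=y_e^{\pm1}$ when $e_i=e^{\pm1}$. In the image of our product, the
terms between successive letters $z^{\pm1}$ are
$$
y_1,\quad y_1c_1y_2,\quad y_2,\quad y_2c_2y_3,\quad\dots,\quad y_r.
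$$
None is trivial. Indeed, if $y_ic_iy_{i+1}=1$ then killing all the
$y_e$ gives $c_i=1$, and then $e_{i+1}=e_i^{-1}$, contrary to
\eqref{item-reduced}. Similarly, the adjacent terms $y_ic_iy_{i+1}$ and
$y_{i+1}$ together determine $(c_i,e_{i+1})$. A $(2k+1)$st power with
block length $j$ in the displayed sequence would contain $kj$
consecutive such couples, repeating with period $j$. This is ruled out
by \eqref{item-aperiodic}. So the special case applies, and the image
is nontrivial.
\end{proof}

\section{The multiplicative group}
\label{sec-group}

\noindent
Let $K$ and $p$ be as in theorem~\ref{thm-main}. Write $\mu$ for the
group of $p$-power roots of unity in $K$, and $m$ for its order. We
take $n$ to be a power of $p$ divisible by $m$ and as large as
section~\ref{sec-preparation} requires. Let $F$ be free on $a,b$, and set
$$
R=F^n,\quad N=R^n,\quad H=F/R,\quad B=R/N,\quad \Gamma=F/N.
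$$
Then $H=B(a,b)$. Since $R$ is free, $B$ is also a free Burnside group,
and theorem~\ref{thm-Ol} applies to it. In this section we construct
$G$, by an equivariant version of Adian's central extension of a
Burnside group \cite[Ch.~VII]{Adian}, \cite[\S31]{Ol}.

\begin{lemma}[Finite subgroups]
\label{lem-finite}
Every element of order $p$ in $\Gamma$ lies in $B$, and every finite
subgroup of $\Gamma$ is cyclic.
\end{lemma}

\begin{proof}
Suppose $f\in F-R$ and $f^p\in N$. The group $U=\gend{f}R$ is free, so
the surjection $U\to U/R\cong\Z/p$ lifts to a homomorphism
$U\to\Z/p^2$. This sends $f$ to a generator and $R$ into $p\Z/p^2\Z$.
So it kills $N=R^n$ but not $f^p$, which is a contradiction.

A finite subgroup of $\Gamma$ is a $p$-group, and meets $B$ in a cyclic
group. So it has at most one subgroup of order $p$. Since $p$ is odd it
is cyclic \cite[Lemma~2.3]{Allcock}.
\end{proof}

\begin{lemma}[The central extension]
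\label{lem-extension}
There is a central extension $G$ of $\Gamma$ by $K^*$, all of whose
prime-order elements lie in $K^*$. If $K$ is finite then $G$ is
generated by two elements.
\end{lemma}

\begin{proof}
Set $M=N/[N,R]N^n$, written additively. Conjugation gives an action of
$\Gamma$ on $M$, with $B$ acting trivially. For $\beta\in B$ define
$\pi(\beta)\in M$ as the class of $w^n$, where $w\in R$ is any lift of
$\beta$. The choice of lift is immaterial, because $N$ is central in
$R$ modulo $[N,R]$. The map $\pi$ is $\Gamma$-equivariant and
satisfies $\pi(\beta^j)=j\pi(\beta)$. By theorem~\ref{thm-Ol}, $M$ is a
free $\Z/n$-module with basis the $\pi(A)$, for $A$ a period. It follows
that $M$ is a direct sum of copies of $\Z/n$, one for each
$B$-conjugacy class of cyclic subgroups $\gend\beta$ of order $n$, the
summand being generated by $\pi(\beta)$.

Suppose $\gamma\in\Gamma$ preserves the $B$-class of such a subgroup
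$\gend\beta$. We claim that $\gamma$ fixes $\pi(\beta)$. After
multiplying $\gamma$ by an element of $B$ we may suppose that it
normalizes $\gend\beta$. Then $\gend{\gamma,\beta}$ is finite, hence
cyclic by lemma~\ref{lem-finite}. So $\gamma$ centralizes $\beta$,
proving the claim.

Therefore we can choose one generator from each summand so that
$\Gamma$ permutes the chosen generators. Summing coordinates modulo
$m$ gives an $F$-invariant surjection $N\to\Z/m$. It sends $w^n$ to a
generator whenever $w\in R$ has order $n$ in $B$. Let $P$ be the
quotient of $F$ by its kernel. This is a central extension of $\Gamma$
by $\Z/m$, in which the preimage of every cyclic subgroup of $B$ of
order $n$ is cyclic. Identify $\Z/m$ with $\mu$, and define $G$ as the
central product of $P$ and $K^*$ over~$\mu$.

Suppose $y\lambda\notin K^*$ has prime order, where $y\in P$ and
$\lambda\in K^*$. Then this order is $p$, and the image of $y$ in
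$\Gamma$ has order $p$. By lemma~\ref{lem-finite} and
theorem~\ref{thm-Ol}, this image lies in a cyclic subgroup of $B$ of
order~$n$. So $\gend{y}\mu$ is cyclic of order $pm$, and $y^p$
generates $\mu$. Now $(y\lambda)^p=1$ shows that $\lambda$ has order
$pm$, contrary to the definition of~$m$.

If $K$ is finite then $G$ is the direct product of the two-generator
$p$-group $P$ and a cyclic group of order prime to $p$. So it is
generated by two elements.
\end{proof}

Let $\Lambda$ be the quotient of the group algebra $K[G]$ obtained by
identifying each element of $K^*\leq G$ with the corresponding scalar.
Any set of lifts to $G$ of the elements of $\Gamma$ is a $K$-basis for
$\Lambda$. So each $f\in\Lambda$ has a support $\supp f\subseteq\Gamma$,
whose size we call $|f|$. The elements with $|f|=1$ are exactly the
elements of $G$. A bar will indicate the image in $\Gamma$ of an
element of~$G$.

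\begin{lemma}[Automatic freeness]
\label{lem-free}
Let $V$ be any nonzero $\Lambda$-module. Then $G$ acts freely on
$V-\{0\}$. Furthermore, suppose $v\in V-\{0\}$ and $f\in\Lambda-\{0\}$.
\begin{enumerate}
\item\label{item-one-vector} If $fv=0$ then $|f|\geq3$.
\item\label{item-two-vectors} If $u\in V-(Gv\cup\{0\})$ and
$f_1v+f_2u=0$ with $f_1,f_2\in\Lambda$ not both zero, then
$|f_1|+|f_2|\geq3$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first claim is the reduction to prime-order elements used in
\cite[proof of Thm.~1.1]{Allcock}. Suppose $g\neq1$ fixes a nonzero
vector. Then so does the scalar $g^{n^2}$, which is therefore~$1$. So
some power of $g$ has prime order. This power is a scalar other
than~$1$ that fixes a nonzero vector, which is absurd.

For \eqref{item-one-vector}, if $gv+g'v=0$ then $-g^{-1}g'\in G$ fixes
$v$, so $\bar g=\bar g'$. Relations with one term are obviously
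impossible. For \eqref{item-two-vectors}, the only case not covered by
\eqref{item-one-vector} is $gv+g'u=0$, and this would give $u\in Gv$.
\end{proof}

\section{Generic elements}
\label{sec-generic}

\noindent
Let $\cC$ and $T$ be the Cayley graphs of $\Gamma$ and $H$, with edges
from $x$ to $xa$ and $xb$. Distances and balls in $\Gamma$ are taken in
$\cC$. We devote this section to the following theorem. If $h$ were a
new free generator then the pairs $(x,xh)$ would join the balls in a
forest, and the conclusion would hold with $1$ in place of $\frac54$.

\begin{theorem}[Generic elements]
\label{thm-generic}
For every integer $\rho\geq0$ there exists $h\in\Gamma$ with the
following property. If $X\subseteq\Gamma$ is finite and nonempty, and
$X\cup Xh$ is covered by $\kappa$ balls of radius $\rho$, then
$$|X|\leq\tfrac54(\kappa-1).$$
\end{theorem}

The reason for using $\Gamma$ rather than $H$ is that it gives us
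infinitely many letters. Let $E$ be the set of edges of $T$. Any path
in $\cC$ projects to $T$, so it spells a word in $E^{\pm1}$. We call the
image of this word in $B(E)$ the \emph{value} of the path. The next
lemma is a form of the Magnus--Shmel'kin embedding \cite{Shmelkin}.

\begin{lemma}[Values]
\label{lem-values}
A path in $\cC$ is closed if and only if its value is~$1$. So two paths
with the same start and the same value have the same end.
\end{lemma}

\begin{proof}
The covering $\cC\to T$ corresponds to the subgroup $\pi_1(T)^n$ of
$\pi_1(T)\cong R$. So a closed path has value~$1$. Conversely, suppose a
path has value~$1$. Its projection crosses each edge of $T$
algebraically $0$ times modulo $n$. So the boundary of the projection
vanishes modulo $n$, and the projection is a loop. Killing the edges of
a spanning tree maps the free group on $E$ onto $\pi_1(T)$, and sends
our word to the class of this loop. So that class lies in $\pi_1(T)^n$,
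and the path is closed.
\end{proof}

\begin{lemma}[Small overlaps]
\label{lem-word}
For every $\e>0$ there are arbitrarily long words $w$ in $a,b$ such
that, writing $L$ for the length of $w$,
\begin{enumerate}
\item\label{item-simple} every path in $\cC$ labelled $w$ projects to a
path in $T$ with $L$ distinct edges;
\item\label{item-overlap} two paths in $\cC$ labelled $w$, with
different starting points, have at most $\e L$ edges in common.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\tau_1,\tau_2,\ldots\in\{0,1\}$ be the Thue--Morse sequence, which
contains no cube. Let $\sigma_i$ be $1$ if $i$ is a square and $0$
otherwise. For large $J$ we take
$$
w=\prod_{i=1}^J ab^{1+\sigma_i+2\tau_i}.
$$
The length of the $i$th run of $b$'s determines $\sigma_i$ and
$\tau_i$. The word $w$ contains no fifth power $u^5$. Otherwise $u$
would contain $a$, say $j$ times, and $5j-1$ consecutive $\tau_i$ would
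have period $j$, giving a cube. So \eqref{item-simple} follows from
\eqref{eq-tenth}. Also, a subword that occurs at two different places
in $w$ has length $O(\sqrt J)$. This is because any longer subword
contains the complete runs for two consecutive squares $i^2$ and
$(i+1)^2$, and the gap $2i+1$ determines its position.

For \eqref{item-overlap}, suppose the $i$th and $j$th edges of the
first path are the $i'$th and $j'$th edges of the second, where $i<j$.
Both paths cross all edges forwards, and they start at different
points, so $i\neq i'$. Let $u$ be the subword of $w$ in positions
$i,\dots,j-1$. If $j'<i'$ then $u$ times the subword in positions
$j',\dots,i'-1$ is trivial in $H$. This product is a positive word with
no tenth power, contrary to \eqref{eq-tenth}. So $j'>i'$, and $u$ is
equal in $H$ to the subword $u'$ in positions $i',\dots,j'-1$. The
reduced form of $u{u'}^{-1}$ contains no tenth power, so it is empty.
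That is, $u$ occurs at two different places, and $j-i=O(\sqrt J)$.
Since $L\geq2J$, the claim follows for large $J$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm-generic}]
We regard a ball as a connected subgraph of $\cC$, and let $\nu$ bound
the numbers of vertices and edges in a ball of radius~$\rho$. Choose
$\e$ and then $w$ as in lemma~\ref{lem-word}, with $L>10$ and
\begin{equation}
\label{eq-choice}
(2\nu+4\nu\e L)\cdot\frac{10}{L}<\frac1{1000}.
\end{equation}
Let $h$ be the image of $w$ in $\Gamma$. Suppose that $X\neq\emptyset$
and $\kappa$ balls are as in the theorem, but $|X|>\frac54(\kappa-1)$.
For $x\in X$ we call the path labelled $w$ from $x$ to $xh$ a
\emph{tube}. Assign each end of each tube to one of the balls that
contain it. We will construct a closed path in $\cC$ that violates
lemma~\ref{lem-marked}.

{\it Step 1: marking the letters.}
Mark each edge of $T$ independently with probability $10/L$. Call an
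edge of $\cC$ marked if its image is. Call a tube \emph{good} if
\begin{enumerate}
\item[(a)] it has at least $1$ and at most $1000$ marked edges;
\item[(b)] the balls assigned to its ends contain no marked edges;
\item[(c)] none of its marked edges lies on another tube with an end in
one of these balls.
\end{enumerate}
By lemma~\ref{lem-word}\eqref{item-simple}, the number of marked edges
on a tube is binomially distributed with mean~$10$. So (a) fails with
probability at most $\exp(-10)+1/100$. At most $4\nu$ other tubes are
involved in (c). By lemma~\ref{lem-word}\eqref{item-overlap} and
\eqref{eq-choice}, the probability that (b) or (c) fails is less than
$1/1000$. So each tube is good with probability more than $49/50$. We
fix a marking for which at least $\frac{49}{50}|X|$ tubes are good.

{\it Step 2: a branching graph.}
Form the graph with a vertex for each ball and an edge for each good
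tube. Since $\frac{49}{50}\cdot\frac54>\frac65$, it satisfies
\begin{equation}
\label{eq-dense}
\#\hbox{edges}>\tfrac65(\#\hbox{vertices}-1).
\end{equation}
Let $\Delta_0$ be minimal among its nonempty subgraphs that satisfy
\eqref{eq-dense}. By minimality it is connected and has no vertex of
degree less than~$2$. If it is a cycle then \eqref{eq-dense} says that
it has length at most~$5$. Otherwise, any five consecutive vertices of
a reduced path include one of degree at least~$3$. For if not, they
would be distinct, and deleting them and the six edges that meet them
would preserve \eqref{eq-dense}.

Define $\Delta$ by subdividing each edge of $\Delta_0$ into as many
edges as its tube has marked edges. By (a), either $\Delta$ is a cycle
of length at most $5000$, or it satisfies the degree conditions of
lemma~\ref{lem-paths} with $D=5000$. Each directed edge $f$ of $\Delta$
corresponds to a directed marked edge $\hat f$ of $\cC$. We write
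$e(f)\in E^{\pm1}$ for the letter that $\hat f$ spells.

Fix a vertex of $\Delta$ and consider the directed edges $f$ that leave
it. The starting points of the corresponding $\hat f$ can be joined to
each other by unmarked paths. At a subdivision vertex we use part of
the tube. At a vertex of $\Delta_0$ we use the unmarked ends of the
tubes and the ball, which is unmarked by~(b). Also, these $\hat f$ are
distinct. This follows from (c) if they lie on different tubes, and
otherwise from the fact that a tube has no repeated edge.

{\it Step 3: the contradiction.}
Given a reduced path $ff'$ in $\Delta$, let $c$ be the value of an
unmarked path from the end of $\hat f$ to the start of $\hat f'$. We
label $ff'$ by $(c,e(f'))$. By lemma~\ref{lem-values}, $f$ and this
label determine $\hat f'$, hence $f'$. Furthermore, if
$e(f')=e(f)^{-1}$ then $c\neq1$. Otherwise $\hat f'$ would be the
reverse of $\hat f$, so $f'$ would be the reverse of $f$.

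There is a reduced path $f_1\cdots f_r$ in $\Delta$, with $r\geq1$,
that ends where it starts and whose labels contain no $k$th power. If
$\Delta$ is a cycle we go around it once, using $k>5000$. Otherwise we
take a long path from lemma~\ref{lem-paths} and keep the part between
two visits to the same vertex. Join $\hat f_1,\dots,\hat f_r$
cyclically by unmarked paths. The result is a closed path in $\cC$, so
its value
$$
e(f_1)\,c_1\,e(f_2)\,c_2\cdots e(f_r)\,c_r
$$
is trivial. This contradicts lemma~\ref{lem-marked}.
\end{proof}

\section{The addition}
\label{sec-addition}

\noindent
In this section we finish the proof of theorem~\ref{thm-main}. Given a
proper ideal $I$ of $\Lambda$, we write $v$ for the image of $1$ in
$\Lambda/I$. We will enlarge $I$ until every $v+gv$ lies in
$Gv\cup\{0\}$. What we carry from one step to the next is a linear
isoperimetric inequality.

Call $I$ \emph{tame} if it is proper, and there are a finite set
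$S\subseteq I$ and a positive integer $c$ such that every $f\in I$ is a
sum of at most $c|f|$ terms $ys$ with $y\in G$ and $s\in S$. The zero
ideal is tame. We may and will suppose that $|s|\leq c$ for all
$s\in S$.

\begin{lemma}[Defining one more sum]
\label{lem-step}
Suppose $I$ is tame, $g\in G-K^*$, and $(1+g)v\notin Gv$ in
$\Lambda/I$. Then there exists $h\in\Gamma$ such that, for every lift
$\tilde h\in G$ of $h$, the ideal $I'=I+\Lambda(\tilde h-1-g)$ is tame.
\end{lemma}

\begin{proof}
Set $u=(1+g)v$, which is nonzero by lemma~\ref{lem-free}. Let $S$ and
$c$ be as above, and let $d$ bound the diameters of the supports of
$1+g$ and of the elements of $S$. Set $q=600c^2$ and take $h$ from
theorem~\ref{thm-generic} with $\rho=2qd$.

Any $f\in I'$ can be written
\begin{equation}
\label{eq-expression}
f=f_0+\sum_{x\in X}y_x(\tilde h-1-g),
\end{equation}
where $f_0\in I$, $X\subseteq\Gamma$ is finite, and $y_x\in G$ is a lift
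of $x$. Set $t=|X|$. Since $|f_0|\leq|f|+3t$, we can write $f_0$ as a
sum of at most $c(|f|+3t)$ terms $ys$. Our goal is to bound $t$, so
suppose $t\geq1$.

Let $W\subseteq\Gamma$ be the union of $X$, $X\bar g$, $Xh$ and the
supports of these terms. Then $|W|\leq6c^2(|f|+t)$. Make $W$ into a
graph by joining two points if they lie in the support of a single one
of the terms $ys$, or have the form $x,x\bar g$ with $x\in X$. Adjacent
points are at distance at most $d$ in $\cC$. Define the \emph{weight}
of a component $Y$ of $W$ as $|Y\cap X|+|Y\cap Xh|$. The weights add up
to $2t$.

Suppose $Y$ has positive weight and is disjoint from $\supp f$. The
part of $f_0$ supported in $Y$ is a sum of some of the terms $ys$, so
it lies in $I$. Taking the part of \eqref{eq-expression} supported in
$Y$ and applying it to $v$ gives
$$
\sum_{x\in X,\ xh\in Y}y_x\tilde h\,v\;-\sum_{x\in X\cap Y}y_x\,u\;=\;0
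\qquad\hbox{in }\Lambda/I.
$$
By lemma~\ref{lem-free}\eqref{item-two-vectors}, $Y$ has weight at
least~$3$. It follows that at most $|f|+\frac23t$ components have
positive weight.

Next we cover these components by balls. In a component $Y$, choose a
maximal set of points at pairwise graph distance more than $2q$. The
balls in $\cC$ of radius $\rho$ around these points cover $Y$. If there
are at least two such points, then their $q$-neighborhoods in the graph
$Y$ are disjoint and each has at least $q$ points. So we have used at
most $1+|Y|/q$ balls. Altogether, $X\cup Xh$ is covered by at most
$|f|+\frac23t+\frac1{100}(|f|+t)$ balls of radius $\rho$. Now
theorem~\ref{thm-generic} gives
$$
t\leq\tfrac54\Bigl(|f|-1+\tfrac23t+\tfrac1{100}(|f|+t)\Bigr),
$$
which simplifies to
\begin{equation}
\label{eq-count}
37t\leq303|f|-300.
\end{equation}

For $f=1$ this is incompatible with $t\geq1$, while $t=0$ would give
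$1\in I$. So $I'$ is proper. For any $f\in I'$ we have $t\leq9|f|$, so
\eqref{eq-expression} expresses $f$ as a sum of at most $(9+28c)|f|$
terms $ys$ with $s\in S\cup\{\tilde h-1-g\}$. So $I'$ is tame.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm-main}\eqref{item-action}]
List the elements of $G-K^*$ as $g_1,g_2,\dots$, and set $I_0=0$.
Suppose the tame ideal $I_{j-1}$ has been defined. If
$(1+g_j)v\in Gv$ in $\Lambda/I_{j-1}$ then set $I_j=I_{j-1}$. Otherwise
let $I_j$ be the tame ideal obtained by applying lemma~\ref{lem-step}
to $g_j$. The union $I$ of the $I_j$ does not contain $1$, so
$V=\Lambda/I$ is nonzero.

In $V$ we have $(1+g)v\in Gv\cup\{0\}$ for all $g\in G$. This holds by
construction if $g\notin K^*$, and is obvious if $g\in K^*$. Since
$gv+g'v=g(1+g^{-1}g')v$, the set $Gv\cup\{0\}$ is closed under addition.
So it is all of $V$. That is, $G$ is transitive on $V-\{0\}$. It acts
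freely there by lemma~\ref{lem-free}.
\end{proof}

It remains to count the near-fields obtained. For this we need to know
that the construction never stops.

\begin{lemma}[Tame ideals are too small]
\label{lem-never-stops}
If $I$ is tame then $(1+g)v\notin Gv$ in $\Lambda/I$, for some
$g\in G-K^*$.
\end{lemma}

\begin{proof}
Let $S$ and $c$ be as above, and let $d$ bound the diameters of the
supports of the elements of $S$. Since $\Gamma$ is infinite, we can
choose $g$ with $\bar g$ at distance more than $3cd$ from~$1$. Suppose
$f=1+g-g'$ lies in $I$ for some $g'\in G$. Then $f\neq0$, so $|f|=3$ by
lemma~\ref{lem-free}\eqref{item-one-vector}. Write $f$ as a sum of at
most $3c$ terms $ys$, and join two points if they lie in the support of
a single term. The part of $f$ supported in any component lies in $I$.
By the same lemma, all three points of $\supp f$ lie in one component.
So $\bar g$ is within $3cd$ of~$1$, which is a contradiction.
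\end{proof}

\begin{proof}[Proof of theorem~\ref{thm-main}\eqref{item-finite}]
Lemma~\ref{lem-extension} shows that $G$ is generated by two elements.
By lemma~\ref{lem-never-stops}, lemma~\ref{lem-step} is applied
infinitely often in the construction, whatever choices are made. Each
time there are $|K^*|\geq3$ choices for $\tilde h$. Identifying $V$
with $G\cup\{0\}$, the choice made is the value of the sum $1+g_j$ in
the resulting near-field. So we obtain $2^{\aleph_0}$ different
additions on $G\cup\{0\}$. An isomorphism between two of these
near-fields is determined by an automorphism of $G$. Since $G$ is
finitely generated it has only countably many automorphisms. So there
are $2^{\aleph_0}$ isomorphism classes.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AdianProducts}
S. I. Adian, Periodic products of groups,
{\it Trudy Mat. Inst. Steklov.} {\bf142} (1976) 3--21.

\bibitem{Adian}
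S. I. Adian, {\it The Burnside Problem and Identities in Groups},
Springer, 1979.

\bibitem{Allcock}
D. Allcock, Spherical space forms revisited,
{\it Trans. Amer. Math. Soc.} {\bf370} (2018).

\bibitem{Amelio}
M. Amelio, Non-split sharply 2-transitive groups of bounded exponent,
arXiv:2509.11958.

\bibitem{AG}
S. Andr\'e and V. Guirardel, Finitely generated simple sharply
2-transitive groups, arXiv:2212.06020.

\bibitem{Coulon}
R. Coulon, Detecting trivial elements of periodic quotients,
{\it Bull. Soc. Math. France} {\bf146} (2018); arXiv:1211.4267, first
theorem of the introduction.

\bibitem{HO}
M. Hull and D. Osin, Transitivity degrees of countable groups and
acylindrical hyperbolicity, {\it Israel J. Math.} {\bf216} (2016)
307--353.

\bibitem{JM}
E. Jabara and P. Mayr, Frobenius complements of exponent dividing
$2^m\cdot9$, {\it Forum Math.} {\bf21} (2009) 217--220.

\bibitem{Jacobson}
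N. Jacobson, Structure theory for algebraic algebras of bounded degree,
{\it Ann. of Math.} {\bf46} (1945) 695--707.

\bibitem{Mayr}
P. Mayr, Sharply 2-transitive groups with point stabilizer of exponent
3 or 6, {\it Proc. Amer. Math. Soc.} {\bf134} (2006) 9--13.

\bibitem{Ol}
A. Yu. Ol'shanskii, {\it Geometry of Defining Relations in Groups},
Kluwer, 1991.

\bibitem{Pegden}
W. Pegden, Highly nonrepetitive sequences: winning strategies from the
local lemma, {\it Random Structures Algorithms} {\bf38} (2011) 140--161.

\bibitem{Rosenfeld}
M. Rosenfeld, Another approach to non-repetitive colorings of graphs of
bounded degree, {\it Electron. J. Combin.} {\bf27} (2020).

\bibitem{Shmelkin}
A. L. Shmel'kin, Wreath products and varieties of groups,
{\it Izv. Akad. Nauk SSSR Ser. Mat.} {\bf29} (1965) 149--170.

\bibitem{Sirvanjan}
V. L. \v Sirvanjan, Embedding the group $B(\infty,n)$ in the group
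$B(2,n)$, {\it Izv. Akad. Nauk SSSR Ser. Mat.} {\bf40} (1976) 190--208.

\bibitem{Suchkov}
N. M. Suchkov, Finiteness of some sharply doubly transitive groups,
{\it Algebra and Logic} {\bf40} (2001).

\bibitem{Zassenhaus}
H. Zassenhaus, \"Uber endliche Fastk\"orper,
{\it Abh. Math. Sem. Univ. Hamburg} {\bf11} (1935) 187--220.

\bibitem{ZLMS}
A. Kh. Zhurtov, D. V. Lytkina, V. D. Mazurov and A. I. Sozutov, On
periodic groups acting freely on abelian groups,
{\it Proc. Steklov Inst. Math.} {\bf285} (2014), suppl.~1.

\end{thebibliography}

\end{document}
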